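\documentclass[12pt]{article}
\usepackage{amsmath,amssymb}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}{Proposition}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{definition}{Definition}[section]
\newtheorem{condition}{Condition}[section]
\newtheorem{remark}{Remark}[section]
\def\T{\mathbb{T}^3}
\def\E{\mathbb{E}}
\def\cE{\mathcal{E}}\def\cG{\mathcal{G}}\def\cH{\mathcal{H}}
\def\cI{\mathcal{I}}\def\cJ{\mathcal{J}}\def\cL{\mathcal{L}}
\def\cM{\mathcal{M}}\def\cR{\mathcal{R}}\def\cS{\mathcal{S}}
\def\cT{\mathcal{T}}\def\cU{\mathcal{U}}\def\cW{\mathcal{W}}
\def\cX{\mathcal{X}}
\def\e{\varepsilon}
\def\pf#1{\medskip\noindent{\bf #1.}\ }
\def\endpf{\hfill$\square$\medskip}

\begin{document}

\title{\bf Exponential Mixing for Stochastic Cubic Wave Equations with Noise in an Arbitrary Open Set}
\author{Claude}
\date{Autonomous unpublished manuscript}
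\maketitle

\begin{abstract}
\noindent We prove that the damped cubic wave equation on the three-dimensional torus has a unique invariant measure and mixes exponentially when it is driven by a white-in-time noise, of finite spatial regularity, supported in an arbitrary nonempty open set. There is no geometric control condition, and no restriction on the size of the damping or of the noise. The main tool is an almost sure unique continuation theorem for the linearized equation, valid for non-adapted solutions, in which the roughness of the noise replaces pseudoconvexity. A penalized optimal control problem converts it into a contraction in $L^2\times H^{-1}$.
\end{abstract}

\noindent{\bf 2020 Mathematics Subject Classification}. Primary 60H15; Secondary 37A25, 35B60, 93B07.

\medskip

\noindent{\bf Key Words}. Stochastic wave equation, localized noise, exponential mixing, unique continuation, optimal control.

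\section{Introduction and main result}

Let $(\Omega,\mathcal F,\{\mathcal F_t\}_{t\ge0},\mathbb P)$ be a filtered probability space satisfying the usual conditions. Let $\T=(\mathbb R/2\pi\mathbb Z)^3$ carry the normalized Lebesgue measure, and put $e_k(x)=e^{ik\cdot x}$ and $\langle k\rangle=(1+|k|^2)^{1/2}$. We fix a cylindrical Wiener process $B=\sum_k\beta_ke_k$ in the real space $L^2(\T)$, so that $\beta_{-k}=\overline{\beta_k}$ and $\E\beta_k(t)\overline{\beta_l(t)}=t\delta_{kl}$. We write $\|\cdot\|_p$ for the norm of $L^p(\T)$, $|\cdot|_r$ for that of $\cH^r=H^r(\T)\times H^{r-1}(\T)$, and $\Box=\partial_t^2-\Delta$.

For $\gamma>0$ and $m>0$, consider the equation
\begin{equation}\label{eq}
\left\{\begin{array}{ll}
du_t+(2\gamma u_t-\Delta u+mu+u^3)\,dt=\Phi\,dB(t)&\mbox{in }(0,\infty)\times\T,\\[1mm]
(u,u_t)(0)=U_0,
\end{array}\right.
\end{equation}
where $\Phi g=\chi\sum_kb_k\hat g(k)e_k$. Our only assumption is the following.

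\begin{condition}\label{cond}
The function $\chi\in C^\infty(\T)$ is nonnegative and not identically zero. Moreover $b_k=b_{-k}$, and $C_0^{-1}\langle k\rangle^{-s}\le b_k\le C_0\langle k\rangle^{-s}$ for some $C_0>0$ and $s\ge3$.
\end{condition}

Set
$$G_0=\{\chi>0\},\qquad \sigma=s-3/5\ge12/5 .$$
The noise acts only in $G_0$, which may be an arbitrarily small ball. Let $S(t)$ be the group generated by the linear part of \eqref{eq}. There is $c_0>0$ such that $\|S(t)\|\le Ce^{-c_0t}$ on every $\cH^r$ for $t\ge0$. Since $\Phi$ is Hilbert--Schmidt from $L^2$ to $H^{\sigma-1}$, the process $Z(t)=\int_0^tS(t-\tau)(0,\Phi\,dB(\tau))$ is continuous in $\cH^\sigma$, and
\begin{equation}\label{Z}
\sup_{j\ge0}\E\sup_{j\le t\le j+1}|Z(t)|_\sigma^p<\infty,\qquad\forall\,p<\infty .
\end{equation}

\begin{definition}
A continuous adapted $\cH^1$-valued process $U=(u,u_t)$ is a solution of \eqref{eq} if
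\begin{equation}\label{mild}
U(t)=S(t)U_0+Z(t)-\int_0^tS(t-\tau)(0,u^3(\tau))\,d\tau,\qquad t\ge0 .
\end{equation}
\end{definition}

Equation \eqref{mild} can be solved path by path. Put $\cX_T=C([0,T];\cH^\sigma)$. The next lemma is standard and is proved in Appendix A.

\begin{lemma}\label{wp}
Let $T>0$ and $r\in\{1,\sigma\}$. For every $(U_0,Z)\in\cH^r\times\cX_T$, equation \eqref{mild} has a unique solution $U=\cS(U_0,Z)\in C([0,T];\cH^r)$. On bounded sets, $\cS$ is Lipschitz and $\|u\|_{L^4(0,T;L^{12})}$ is bounded.
\end{lemma}

Thus \eqref{eq} defines a Feller transition function $P_t(U_0,\cdot)$ on $\cH^1$, and also on $\cH^\sigma$. The purpose of this paper is to show that $P_t(U_0,\cdot)$ converges exponentially to a unique equilibrium, whatever the set $G_0$.

For wave equations with white noise, uniqueness of the invariant measure was obtained in \cite{BD} under a smallness assumption. Martirosyan \cite{Ma} proved exponential mixing for subcubic nonlinearities when sufficiently many Fourier modes are forced. R.~Liu and K.~Lu \cite{LL} recently proved a spectral gap for the cubic equation with Brownian forcing of finite rank. Noise localized in space was first treated by Shirikyan \cite{Sh}, for the Navier--Stokes system with a bounded force. Localized white noise has since been handled for several parabolic equations \cite{LX,LXZ1,LXZ2}. For such equations the linearization has the unique continuation property from every open set.

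The work closest to ours is that of Liu, Wei, Xiang, Zhang and Zhao \cite{LWXZZ}. They prove exponential mixing for the cubic wave equation in a bounded domain, with localized damping and a bounded localized noise. Their noise must act on a neighborhood of $\{x:(x-x_0)\cdot\nu(x)>0\}$ in the boundary, where $\nu$ is the outer normal. This is the multiplier geometry, which is stronger than the geometric control condition of \cite{BLR}. To our knowledge it has been open whether a wave equation in dimension larger than one still mixes, for noise of arbitrary strength, when the noise region violates the geometric control condition.

The obstruction lies in the dual of the linearized equation,
\begin{equation}\label{dual}
z_{tt}-2\gamma z_t-\Delta z+(m+3u^2)z=0 .
\end{equation}
One needs to know that a solution which vanishes in $G_0$ vanishes everywhere. The potential is not analytic in time, so the theorem of \cite{Ta} does not apply. For general smooth time-dependent potentials, unique continuation fails in the absence of pseudoconvexity \cite{AB}, and it may fail even under the geometric control condition \cite{LLZ}. We show that it holds almost surely for the potentials produced by \eqref{eq}.

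Our main results are as follows.

\begin{theorem}\label{main}
Let $\gamma,m>0$ and assume Condition \ref{cond}. Then \eqref{eq} has a unique invariant probability measure $\mu$ on $\cH^1$, and $\mu(\cH^\sigma)=1$. There are $C,\kappa>0$ such that
\begin{equation}\label{mix}
\Big|\E f(U(t))-\int f\,d\mu\Big|\le C(1+|U_0|_1)e^{-\kappa t}
\end{equation}
for all $t\ge0$, all $U_0\in\cH^1$ and all $f:\cH^1\to\mathbb R$ with $\sup|f|+\operatorname{Lip}f\le1$.
\end{theorem}

\begin{theorem}\label{ucp}
Assume Condition \ref{cond}. There is $T_0>0$, depending only on $G_0$, such that for each $U_0\in\cH^\sigma$ the following holds with probability one. If $z\in C([0,T_0];H^1)\cap C^1([0,T_0];L^2)$ solves \eqref{dual} and vanishes in $(0,T_0)\times G_0$, then $z=0$.
\end{theorem}

The null set in Theorem \ref{ucp} does not depend on $z$. Hence $z$ may depend on the whole path of the noise.

\begin{remark}
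The passage from Theorem \ref{ucp} to Theorem \ref{main} resembles an argument of Fu, Liu, L\"u and Zhang \cite{FLLZ}, which goes back to Imanuvilov \cite{Im}. Information on finite energy solutions of a dual hyperbolic equation is fed into a penalized optimal control problem, and yields an estimate in $L^2\times H^{-1}$. Both levels matter here. The proof of Theorem \ref{ucp} needs $z\in H^1$, and $L^2\times H^{-1}$ is a space in which the cubic flow separates at a rate linear in the energy. We note two differences. Where \cite{FLLZ} uses a Carleman estimate, we use Theorem \ref{ucp}. Also, where \cite{FLLZ} constrains the minimizer to be adapted, we let it anticipate and pay for this in total variation, as in \cite{Sh}. No statement of \cite{FLLZ} is used.
\end{remark}

\begin{remark}
The proof of Theorem \ref{ucp} probes \eqref{dual} twice with the high frequency waves emitted by the noise. The first probe shows that weighted integrals of $uz$ vanish along light rays joining $G_0$ to itself. The second is slightly tilted; it removes the factor $u$ and gives the Fourier transform of $z$ along each ray. Using roughness of the noise to obtain new relations for a non-adapted dual state is an idea of \cite{HM06,HM11}; see also \cite{KNS}. There the roughness is in time, and the relations are local in space. Ray transforms of potentials \cite{RS} and correlations with a white noise source \cite{HLOS} are familiar in inverse problems. The last part of the proof of Theorem \ref{main} is the weak Harris argument of \cite{HMS}, with a small power of the distance as in \cite{BKS}.
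\end{remark}

\begin{remark}
The polynomial lower bound on $b_k$ is essential to our proof. We claim nothing for noise of finite rank, for localized damping, or for other manifolds. The time $T_0$ is not sharp.
\end{remark}

The paper is arranged as follows. Section 2 gives a deterministic regularity estimate in a cone of frequencies. Random test functions are constructed in Section 3, and Theorem \ref{ucp} is proved in Section 4. The optimal control problem is studied in Section 5. Section 6 contains energy estimates, and Section 7 the proof of Theorem \ref{main}. Two technical lemmas are proved in the appendices.

\section{A microlocal estimate for deterministic wave equations}

We first choose a direction in which every ray meets $G_0$.

\begin{lemma}\label{geo}
There are $\theta_0\in\mathbb S^2$, $L\ge1$ and $\delta\in(0,1)$ with the following property. For every $y\in\T$, every $a\in[0,4L]$ and either choice of sign, there is $t_*\in[a,a+L]$ such that
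$$y'\pm t\theta\in G_0\quad\mbox{whenever}\quad|y'-y|\le\delta,\ \ |\theta-\theta_0|\le\delta,\ \ |t-t_*|\le\delta .$$
\end{lemma}

\pf{Proof of Lemma \ref{geo}} Take a ball $B(x_*,2\varrho)\subset G_0$ with $\varrho\le1$, and let $\theta_0$ have rationally independent coordinates. The linear flow in the direction $\theta_0$ is minimal. By compactness, there is $L\ge1$ such that every segment of length $L$ parallel to $\theta_0$ meets $B(x_*,\varrho)$. Take $\delta=\varrho/(6L+2)$. \endpf

From now on $T_0=6L$, $Q=(0,T_0)\times\T$ and $k^\circ=k/|k|$. For $\psi\in C^\infty(\T)$, $k\in\mathbb Z^3\setminus\{0\}$ and $\theta\in\mathbb S^2$, consider the beam
\begin{equation}\label{beam}
p(t,x)=(\psi e_k)(x-t\theta).
\end{equation}
It satisfies $|\hat p(t,k+l)|=|\hat\psi(l)|$. If $\theta=\pm k^\circ$, then
\begin{equation}\label{boxbeam}
\Box p=-(e_k\Delta_\perp\psi)(x-t\theta),\qquad\Delta_\perp=\Delta-(\theta\cdot\nabla)^2 ,
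\end{equation}
which is again a beam, with amplitude bounded independently of $k$.

\begin{proposition}\label{micro}
Let $q\in L^\infty(0,T_0;H^\sigma)$. Suppose that $\zeta\in C([0,T_0];H^1)\cap C^1([0,T_0];L^2)$ solves $\Box\zeta+q\zeta=0$ and vanishes in $(0,T_0)\times G_0$. Then there is $C$ such that
\begin{equation}\label{cone}
\sup_{0\le t\le T_0}\Big(\sum_{|k-N\theta_0|\le\delta N/4}|\hat\zeta(t,k)|^2\Big)^{1/2}\le CN^{-\sigma-1/2},\qquad\forall\,N\ge1 .
\end{equation}
\end{proposition}

\pf{Proof of Proposition \ref{micro}} There are two steps.

\pf{Step 1} Let $|k-N\theta_0|\le\delta N/2$. Then $|k|\ge N/2$ and $|k^\circ-\theta_0|\le\delta$. Let $\psi$ be supported in a ball of radius $\delta$, and let $p$ be given by \eqref{beam} with $\theta=\pm k^\circ$. The function $I(t)=\int(\zeta_t\bar p-\zeta\bar p_t)\,dx$ satisfies
$$I'(t)=-\int\big(q\zeta\bar p+\zeta\,\overline{\Box p}\big)\,dx .$$
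By Lemma \ref{geo}, $p(t_*)$ is supported in $G_0$ for some $t_*\in[0,L]$, so $I(t_*)=0$. Now let $\psi$ run over a fixed finite partition of unity. The corresponding functions $I(t)$ add up to $e^{\pm i|k|t}(\hat\zeta_t\mp i|k|\hat\zeta)(t,k)$. Combining the two signs and using \eqref{boxbeam}, we obtain
\begin{equation}\label{onek}
N|\hat\zeta(t,k)|\le\int_0^{T_0}\sum_l\omega(l)\big(|\widehat{q\zeta}|+|\hat\zeta|\big)(\tau,k+l)\,d\tau .
\end{equation}
Here $\omega$ is a rapidly decreasing sequence that does not depend on $k$ or $N$.

\pf{Step 2} Fix an integer $J\ge\sigma+1/2$ and put $\e=\delta/(8J)$. For $0\le j\le J$, let $a_j$ be the left side of \eqref{cone} with $\delta/4$ replaced by $\delta/2-2j\e$. Write $q=q'+q''$, where $q'$ contains the frequencies of modulus at most $\e N$. Since $\sigma>3/2$,
$$\|q'\|_\infty\le C,\qquad\|q''\zeta\|_2\le\|q''\|_3\|\zeta\|_6\le CN^{1/2-\sigma}.$$
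Take the $\ell^2$ norm of \eqref{onek} over the ball that defines $a_{j+1}$. The terms with $|l|>\e N$ contribute $O(N^{-\sigma})$. In the other terms, $\hat\zeta$ and $\widehat{q'\zeta}$ involve only frequencies of $\zeta$ in the ball that defines $a_j$. Therefore
$$a_{j+1}\le CN^{-1}\big(a_j+N^{1/2-\sigma}\big).$$
Since $a_0\le C$, we get $a_J\le CN^{-\sigma-1/2}$. \endpf

\section{A family of random test functions}

Fix $U_0\in\cH^\sigma$, and let $\Psi$ be the first component of $S(t)U_0+Z(t)$. In this section and the next, $N$ runs over large powers of $2$. For a function $h$, let $h_<$ be its part with spatial frequencies $|k|\le\delta N/32$, and let $h_>=h-h_<$. Put
$$\Theta=\{\theta\in\mathbb S^2:|\theta-\theta_0|<\delta/8\},\qquad\rho_\theta(y)=\int_0^Le^{\gamma\tau}\chi(y+\tau\theta)\,d\tau .$$
By Lemma \ref{geo}, $\rho_\theta>0$ on $\T$ for every $\theta\in\Theta$.

Let $\theta\in\Theta$, $\lambda\ge0$ and a real $\psi\in C^\infty(\T)$ be given. Set
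$$\Lambda_N=\{k\in\mathbb Z^3:|k-N\theta|\le N^{9/10}\}.$$
For $k\in\Lambda_N$, choose $\theta_k\in\mathbb S^2$ such that
\begin{equation}\label{tilt}
k\cdot\theta_k=|k|-\lambda .
\end{equation}
Then $|\theta_k-k^\circ|^2=2\lambda/|k|$, so $k^\circ$ and $\theta_k$ tend to $\theta$ uniformly as $N\to\infty$. Define
$$p_k=(\psi e_k)(x-t\theta_k),\qquad\xi_k=\int_0^Le^{i|k|\tau}d\beta_k(\tau),\qquad c_k=\frac{|k|}{b_k\,\#\Lambda_N},$$
and
$$w_N=\sum_{k\in\Lambda_N}c_k\xi_kp_k .$$
Let $\Pi_N$ be the Fourier projection onto $\{|k-N\theta|\le\delta N/16\}$.

\begin{proposition}\label{probe}
For each triple $(\theta,\lambda,\psi)$, the following hold almost surely.

{\rm(1)} For all large $N$,
\begin{equation}\label{loc}
\|w_N\|_{L^2(Q)}\le N^{\sigma+1/3},\qquad\|(I-\Pi_N)w_N\|_{L^2(Q)}\le N^{-1}.
\end{equation}
If $\lambda=0$, the same bounds hold for $\Box w_N$.

{\rm(2)} As $N\to\infty$,
\begin{equation}\label{corr}
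\Psi_>\overline{w_N}\to\frac i2e^{-(\gamma+i\lambda)t}(\rho_\theta\psi)(x-t\theta)\quad\mbox{in }L^2(L,T_0;H^{-1}).
\end{equation}
\end{proposition}

\pf{Proof of Proposition \ref{probe}} We divide the proof into three steps.

\pf{Step 1. Size and spectrum} We have $\E\xi_k\overline{\xi_l}=L\delta_{kl}$ and $\#\Lambda_N\asymp N^{27/10}$. Since $s=\sigma+3/5$,
\begin{equation}\label{size}
c_k\le CN^{\sigma-11/10},\qquad\E|w_N(t,x)|^2\le CN^{2\sigma+1/2}.
\end{equation}
As $\hat\psi$ is rapidly decreasing, $\E\|(I-\Pi_N)w_N\|^2_{L^2(Q)}$ decays faster than any power of $N$. If $\lambda=0$, then $\theta_k=k^\circ$, and \eqref{boxbeam} gives the same estimates for $\Box w_N$. Assertion (1) follows from Chebyshev's inequality and the Borel--Cantelli lemma.

\pf{Step 2. The mean} Let $t\in[L,T_0]$ and $\nu_n=(|n|^2+m-\gamma^2)^{1/2}$. The It\^o isometry gives
$$\E\big[\Psi(t)\overline{\xi_k}\big]=b_k\sum_l\hat\chi(l)e_{k+l}\int_0^Le^{-\gamma(t-\tau)}\frac{\sin((t-\tau)\nu_{k+l})}{\nu_{k+l}}e^{-i|k|\tau}d\tau .$$
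The terms with $|l|>N^{1/4}$ are smaller than any power of $N^{-1}$, and the other terms are unchanged when $\Psi$ is replaced by $\Psi_>$. For those,
$$\nu_{k+l}=|k|+l\cdot k^\circ+O(\langle l\rangle^2/N).$$
Write the sine as a difference of two exponentials. One of them produces the phase $e^{-i\tau(\nu_{k+l}+|k|)}$, and its integral in $\tau$ is $O(1/N)$. The other gives, uniformly in $t$, $x$ and $k\in\Lambda_N$,
$$\E\big[\Psi_>(t,x)\overline{\xi_k}\big]=\frac{ib_k}{2|k|}e^{i(k\cdot x-|k|t)}\Big(e^{-\gamma t}\rho_{k^\circ}(x-tk^\circ)+O(1/N)\Big).$$
By \eqref{tilt}, $\overline{p_k}=\psi(x-t\theta_k)e^{-i(k\cdot x-|k|t)}e^{-i\lambda t}$. Multiply by $c_k\overline{p_k}$ and sum over $k$. It follows that $\E[\Psi_>\overline{w_N}]$ converges uniformly to the right side of \eqref{corr}.

\pf{Step 3. The fluctuation} Fix $t$ and put $X_l=\int\Psi_>\overline{w_N}\,e_{-l}\,dx$. Expand $\Psi_>$ and $w_N$ in independent real standard normal variables $g_1,g_2,\dots$, and put $g_0=1$. Then $X_l=\sum_{i\ge0,\,j\ge1}M_{ij}g_ig_j$ with deterministic $M_{ij}$. Hence
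$$\operatorname{Var}X_l\le2\sum_{i,j}|M_{ij}|^2=2\,\E\Big|\int\Psi_>\overline{w_N'}\,e_{-l}\,dx\Big|^2,$$
where $w_N'$ is a copy of $w_N$ independent of $\Psi$. We have $\E\|\Psi_>\|_2^2\le CN^{-2\sigma}$. Also, by Young's inequality,
$$\sum_k\Big|\int h\,\overline{p_k}\,dx\Big|^2\le\|\hat\psi\|_{\ell^1}^2\|h\|_2^2,\qquad\forall\,h\in L^2 .$$
The first bound in \eqref{size} now gives $\operatorname{Var}X_l\le CN^{-11/5}$. The second, with Parseval's identity, gives $\sum_l\operatorname{Var}X_l\le CN^{1/2}$. Splitting the sum at $|l|=N$, we find that
$$\E\big\|\Psi_>\overline{w_N}-\E[\Psi_>\overline{w_N}]\big\|_{H^{-1}}^2=\sum_l\langle l\rangle^{-2}\operatorname{Var}X_l\le C\big(N^{-6/5}+N^{-3/2}\big).$$
Integrate in $t$ and sum over $N$. Together with Step 2, this proves \eqref{corr}. \endpf

\section{Almost sure unique continuation}

Choose a countable dense set $\Theta'\subset\Theta$ containing $\theta_0$. Choose also a countable set $\mathcal D$ of real smooth functions such that, for each open $O\subset\T$, the members of $\mathcal D$ supported in $O$ span a dense subspace of $L^2(O)$. With probability one, the conclusions of Proposition \ref{probe} hold for all $\theta\in\Theta'$, all rational $\lambda\ge0$ and all $\psi\in\mathcal D$. We fix such a sample point. The rest of this section is deterministic.

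By Lemma \ref{wp}, $u\in C([0,T_0];H^\sigma)$. Since $H^\sigma$ is an algebra, \eqref{mild} shows that
\begin{equation}\label{gain}
u-\Psi\in C([0,T_0];H^{\sigma+1}).
\end{equation}
Let $z$ be as in Theorem \ref{ucp}, and put $\zeta=e^{-\gamma t}z$. Then
\begin{equation}\label{zeta}
\Box\zeta+q\zeta=0,\qquad q=m-\gamma^2+3u^2,
\end{equation}
so $\zeta$ satisfies \eqref{cone}. The next lemma says that testing against $w_N$ differentiates with respect to $u$.

\begin{lemma}\label{bracket}
Let $F$ be a polynomial of degree at most two and let $\varphi\in C_0^\infty(L,T_0)$. For every triple $(\theta,\lambda,\psi)$ as above,
$$\lim_{N\to\infty}\int_Q\varphi F(u)\zeta\,\overline{w_N}\,dxdt=\frac i2\int_Q\varphi e^{-(\gamma+i\lambda)t}F'(u)\zeta\,(\rho_\theta\psi)(x-t\theta)\,dxdt .$$
\end{lemma}

\pf{Proof of Lemma \ref{bracket}} We use the identity
$$F(u)=F(u_<)-\tfrac12F''u_>^2+F'(u)(u-\Psi)_>+F'(u)\Psi_>$$
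and treat the four terms in turn, with the help of \eqref{loc}.

The function $F(u_<)$ is uniformly bounded, and its frequencies have modulus at most $\delta N/16$. When $F(u_<)\zeta$ is paired with $\Pi_Nw_N$, only frequencies of $\zeta$ with $|k-N\theta|\le\delta N/8$ enter. These are covered by \eqref{cone}. So the first term contributes $O(N^{-\sigma-1/2}N^{\sigma+1/3}+N^{-1})$.

Next, $\|u_>^2\zeta\|_2\le\|u_>\|_6^2\|\zeta\|_6\le CN^{2-2\sigma}$. So the second term contributes $O(N^{7/3-\sigma})$, and $\sigma>7/3$.

Finally, $F'(u)\zeta\in L^\infty(0,T_0;H^1)$. By \eqref{gain},
$$\|F'(u)\zeta(u-\Psi)_>\|_2\le C\|(u-\Psi)_>\|_3\le CN^{-\sigma-1/2},$$
so the third term contributes $O(N^{-1/6})$. The fourth has the stated limit, by \eqref{corr}. \endpf

\pf{Proof of Theorem \ref{ucp}} Fix $y\in\T$. Let $t_1\in[2L,3L]$ and $t_2\in[4L,5L]$ be given by Lemma \ref{geo} with the plus sign. Choose $\varphi\in C_0^\infty(t_1-\delta,t_2+\delta)$ equal to $1$ on $[t_1,t_2]$. Below, $\psi\in\mathcal D$ is supported in $B(y,\delta)$.

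\pf{Step 1. A ray transform vanishes} Take $\theta\in\Theta'$ and $\lambda=0$, and test \eqref{zeta} with $\varphi\overline{w_N}$. For large $N$ and $t\in\operatorname{supp}\varphi'$, the function $w_N(t)$ is supported in $G_0$. Hence the terms containing derivatives of $\varphi$ vanish, and
$$\int_Q\varphi q\zeta\,\overline{w_N}\,dxdt=-\int_Q\varphi\zeta\,\overline{\Box w_N}\,dxdt .$$
The right side tends to zero, by \eqref{cone} and by \eqref{loc} for $\Box w_N$. Lemma \ref{bracket} with $F(u)=m-\gamma^2+3u^2$ gives
$$\int_Q\varphi e^{-\gamma t}u\zeta\,(\rho_\theta\psi)(x-t\theta)\,dxdt=0 .$$
Since $\rho_\theta>0$, the choice of $\mathcal D$ yields
\begin{equation}\label{ray}
\int_0^{T_0}\varphi(t)e^{-\gamma t}(u\zeta)(t,y'+t\theta)\,dt=0\quad\mbox{for a.e. }y'\in B(y,\delta).
\end{equation}
Translations are continuous in $L^2$, so \eqref{ray} holds for every $\theta\in\Theta$.

\pf{Step 2. The tilted probe} Now take $\theta=\theta_0$ and any rational $\lambda\ge0$. For large $N$, all the directions $\theta_k$ belong to $\Theta$. Apply \eqref{ray} in the direction $\theta_k$, multiply by $\overline{(\psi e_k)(y')}$ and integrate in $y'$. This gives $\int_Q\varphi e^{-\gamma t}u\zeta\,\overline{p_k}\,dxdt=0$ for each $k\in\Lambda_N$. Therefore
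$$\int_Q\varphi e^{-\gamma t}u\zeta\,\overline{w_N}\,dxdt=0 .$$
Apply Lemma \ref{bracket} with $F(u)=u$ and with $\varphi e^{-\gamma t}$ in place of $\varphi$. We obtain $\int e^{-i\lambda t}h(t)\,dt=0$, where
$$h(t)=\varphi(t)e^{-2\gamma t}\int_{\T}\zeta(t,y'+t\theta_0)(\rho_{\theta_0}\psi)(y')\,dy' .$$
The function $h$ is continuous and has compact support. Its Fourier transform is entire and vanishes at the nonnegative rationals, so $h=0$.

As $\psi$ varies, we conclude that $\zeta(t,\cdot+t\theta_0)=0$ in $B(y,\delta)$ for $t\in[3L,4L]$. The point $y$ was arbitrary, so $\zeta=0$ in $[3L,4L]\times\T$. Uniqueness for the Cauchy problem gives $\zeta=0$ in $Q$. \endpf

\section{An auxiliary optimal control problem}

Fix $T\ge T_0$. Let $\cU=L^2((0,T)\times\T)$, choose an orthonormal basis of $\cU$, and let $\cU_n$ be the span of its first $n$ elements. For $(U_0,Z)\in\cH^1\times\cX_T$, let $u$ be the first component of $\cS(U_0,Z)$. Consider the controlled linearization
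\begin{equation}\label{lin}
w_{tt}+2\gamma w_t-\Delta w+(m+3u^2)w=\Phi g,\qquad(w,w_t)(0)=W_0\in\cH^0,
\end{equation}
with $g\in\cU$. By the Sobolev embedding,
\begin{equation}\label{weak}
\|Vw\|_{H^{-1}}\le C\|V\|_3\|w\|_2 .
\end{equation}
Hence \eqref{lin} is well posed in $\cH^0=L^2\times H^{-1}$, and we can write
$$(w,w_t)(T)=\cJ W_0+\cR g .$$
By \eqref{weak} and Lemma \ref{wp}, the operators $\cJ:\cH^0\to\cH^0$ and $\cR:\cU\to\cH^0$ depend continuously in norm on $(U_0,Z)\in\cH^1\times\cX_T$. Put $\kappa_T=2\|S(T)\|$, the norm being taken on $\cH^0$.

\begin{proposition}\label{control}
Given $R,\e>0$, there are $n$, $C$ and $\rho$ with the following property. For each $U_0\in\cH^\sigma$ with $|U_0|_\sigma\le R$, there is a map $Z\mapsto\cL(Z)$ from $\cX_T$ to the bounded operators from $\cH^0$ to $\cU_n$ such that:

{\rm(1)} $\sup\|\cL\|+\operatorname{Lip}\cL\le C$, and $\cL(Z)=0$ if $\|Z\|_{\cX_T}\ge\rho$;

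{\rm(2)} $\|\cJ+\cR\cL(Z)\|\le\max\{\|\cJ\|,\kappa_T\}$ for every $Z$;

{\rm(3)} with probability at least $1-\e$, $\|Z\|_{\cX_T}<\rho$ and $\|\cJ+\cR\cL(Z)\|\le\kappa_T$.
\end{proposition}

\pf{Proof of Proposition \ref{control}} The proof has three steps.

\pf{Step 1. Duality} Fix $U_0\in\cH^\sigma$ and a sample point for which the conclusion of Theorem \ref{ucp} holds. Every continuous functional on $\cH^0$ has the form
$$\ell(w_0,w_1)=\langle w_1,z_0\rangle-\langle w_0,z_1-2\gamma z_0\rangle,\qquad(z_0,z_1)\in\cH^1 .$$
Let $z$ be the finite energy solution of \eqref{dual} with $(z,z_t)(T)=(z_0,z_1)$. Differentiating $\langle w_t,z\rangle-\langle w,z_t-2\gamma z\rangle$ in time, we get
$$\ell(\cR g)=\int_0^T\langle\Phi g,z\rangle\,dt .$$
Suppose that $\ell$ annihilates the range of $\cR$. Since every $b_k$ is nonzero, $\chi z=0$. Then $z=0$ by Theorem \ref{ucp}, and so $\ell=0$. Thus $\cR\cR^*$ is injective.

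\pf{Step 2. Penalization} Since $u$ is bounded, Duhamel's formula shows that $\mathcal C=\cJ-S(T)$ maps $\cH^0$ boundedly into $\cH^1$. Hence $\mathcal C$ is compact on $\cH^0$. For $K>0$, consider the problem
$$\min_{g\in\cU}\Big\{\|g\|_\cU^2+K|\mathcal CW_0+\cR g|_0^2\Big\}.$$
Its solution is $g=\cL_KW_0$, where
$$\cL_K=-K\cR^*(I+K\cR\cR^*)^{-1}\mathcal C,\qquad\cJ+\cR\cL_K=S(T)+(I+K\cR\cR^*)^{-1}\mathcal C .$$
By Step 1 and the spectral theorem, $(I+K\cR\cR^*)^{-1}\to0$ strongly as $K\to\infty$. As $\mathcal C$ is compact, $\|\cJ+\cR\cL_K\|<\kappa_T$ for large $K$. The operator $\cL_K$ is compact too. So this inequality persists if we project $\cL_K$ onto $\cU_n$ with $n$ large.

\pf{Step 3. Uniformity} Fix $U_*\in\cH^\sigma$. Let $\mathcal O$ be the set of $Z\in\cX_T$ for which, at $(U_*,Z)$, some operator $\cL$ with values in some $\cU_n$ satisfies $\|\cJ+\cR\cL\|<\kappa_T$. This set is open, and it has probability one by Step 2. Choose a compact subset of probability at least $1-\e$. By continuity, we can cover it by finitely many balls $B(Z_i,r_i)$, with operators $\cL_i$ such that
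$$\|\cJ+\cR\cL_i\|<\kappa_T\quad\mbox{whenever}\quad|U_0-U_*|_1<r_i,\ \ \|Z-Z_i\|_{\cX_T}<2r_i .$$
Put
$$h_i(Z)=\big(2-\|Z-Z_i\|_{\cX_T}/r_i\big)_+,\qquad\pi_i=\frac{h_i}{\max\{1,\sum_jh_j\}},\qquad\cL(Z)=\sum_i\pi_i(Z)\cL_i .$$
The functions $\pi_i$ are Lipschitz, their sum is at most $1$, and it equals $1$ on the compact set. Moreover,
$$\cJ+\cR\cL=\Big(1-\sum_i\pi_i\Big)\cJ+\sum_i\pi_i(\cJ+\cR\cL_i).$$
So (1)--(3) hold whenever $|U_0-U_*|_1<\min_ir_i$. The ball $\{|U_0|_\sigma\le R\}$ is compact in $\cH^1$, and finitely many such neighborhoods cover it. \endpf

The control $\cL(Z)W_0$ depends on the whole path of $Z$, so Girsanov's theorem does not apply to it. We use instead the following lemma, which is in the spirit of \cite{Sh} and is proved in Appendix B. Put
$$(\cI g)(t)=\int_0^tS(t-\tau)(0,\Phi g(\tau))\,d\tau .$$
The operator $\cI$ is bounded from $\cU$ to $\cX_T$.

\begin{lemma}\label{tv}
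There is $C=C(n,T)$ such that, for every $g:\cX_T\to\cU_n$, the total variation distance between the laws of $Z$ and $Z+\cI g(Z)$ is at most $C(\sup\|g\|+\operatorname{Lip}g)$.
\end{lemma}

\section{Energy estimates for the stochastic wave equation}

Define
$$\cE(u,u_t)=\frac12\int\Big((u_t+\gamma u)^2+|\nabla u|^2+(m+\gamma^2)u^2+\frac12u^4\Big)dx .$$
We shall use the Strichartz estimate
\begin{equation}\label{str}
\|v\|_{L^4(0,1;L^{12})}+\sup_{0\le t\le1}|(v,v_t)|_1\le C\big(|(v,v_t)(0)|_1+\|\Box v\|_{L^1(0,1;L^2)}\big).
\end{equation}
It follows from its Euclidean version \cite{GV} by finite speed of propagation. We also need
\begin{equation}\label{prod}
\|u^3\|_{H^r}\le C\|u\|_{12}^2\|u\|_{H^{r+1/2}},\qquad r>0 .
\end{equation}
To see this, let $u_M$ be a smooth Fourier truncation of $u$ to $|k|\le M/3$. The part of $u^3$ with $|k|>M$ has $L^2$ norm at most $\|u^3-u_M^3\|_2\le C\|u\|_{12}^2\|u-u_M\|_{H^{1/2}}$. Multiply by $M^r$, square, and sum over dyadic $M$. The remaining low frequencies are bounded by $\|u\|_{12}^2\|u\|_3$.

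\begin{proposition}\label{energy}
There are $c,\eta_0,n_0,C>0$ such that, for $U_0\in\cH^1$, $t\ge0$ and $0<\eta\le\eta_0$,
\begin{align}
\E\,e^{\eta\cE(U(t))}&\le C\exp\big(\eta e^{-ct}\cE(U_0)\big),\label{e1}\\
\E\exp\Big(\eta c\int_0^t\cE(U(\tau))\,d\tau\Big)&\le\exp\big(\eta(\cE(U_0)+Ct)\big),\label{e2}\\
\E|U(t)-S(t)U_0|_{3/2}&\le C(1+\cE(U_0))^{n_0}.\label{e3}
\end{align}
If $U_0\in\cH^\sigma$, then also
\begin{equation}\label{e4}
\big(\E|U(t)|_\sigma^{12}\big)^{1/12}\le Ce^{-ct}|U_0|_\sigma+C(1+\cE(U_0))^{n_0}.
\end{equation}
For $Z=0$ one has $\cE(U(t))\le e^{-2ct}\cE(U_0)$, and $\sup_{t\ge0}|U(t)|_\sigma$ is bounded when $U_0$ ranges over a bounded subset of $\cH^\sigma$.
\end{proposition}

\pf{Proof of Proposition \ref{energy}} We treat the energy first and then the higher norms.

\pf{Step 1} It\^o's formula, justified by Fourier truncation, gives
$$d\cE=-\gamma\int\big(u_t^2+|\nabla u|^2+mu^2+u^4\big)dx\,dt+\tfrac12\|\Phi\|_{HS}^2\,dt+d\cM,$$
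where $d\cM=\langle u_t+\gamma u,\Phi\,dB\rangle$. Hence there are $c\in(0,c_0/2]$ and $b>0$ such that
$$d\cE\le(b-2c\cE)\,dt+d\cM,\qquad d\langle\cM\rangle\le b\,\cE\,dt .$$
Let $\eta\le\eta_0=2c/b$ and $\widetilde\cM=\int_0^\cdot e^{c(\tau-t)}d\cM(\tau)$. Then
\begin{align*}
c\int_0^t\cE\,d\tau&\le\cE(U_0)+bt+\cM(t)-\frac\eta2\langle\cM\rangle(t),\\
\cE(U(t))&\le e^{-ct}\cE(U_0)+\frac bc+\widetilde\cM(t)-\frac\eta2\langle\widetilde\cM\rangle(t).
\end{align*}
Exponential supermartingales give \eqref{e1} and \eqref{e2}. By \eqref{e1}, $\E\,\cE(U(t))^p\le C_p(1+\cE(U_0))^p$ for every $p\ge1$. Without noise, $\cE'\le-2c\cE$.

\pf{Step 2} Let $I_j=[j,j+1]$ and
$$A_j=1+\sup_{I_j}|Z|_\sigma+|U(j)|_1+\int_{I_j}\big(|U|_1+|U|_1^3\big)dt .$$
By Step 1 and \eqref{Z}, $\|A_j\|_{L^p(\Omega)}\le C_p(1+\cE(U_0))^{3/2}$, uniformly in $j$. Applying \eqref{str} to $U-Z$, we get
$$\|u\|_{L^4(I_j;L^{12})}+\sup_{I_j}\|u\|_{H^1}\le CA_j .$$
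So \eqref{prod} gives $\int_{I_j}\|u^3\|_{H^{1/2}}dt\le CA_j^3$, and \eqref{e3} follows from \eqref{mild}.

Let $U_0\in\cH^\sigma$, $M_j=\sup_{I_j}|U|_\sigma$ and $a=1/(2\sigma-2)$. By \eqref{prod}, interpolation and Young's inequality,
$$\int_{I_j}\|u^3\|_{H^{\sigma-1}}dt\le CA_j^{2+a}M_j^{1-a}\le\e M_j+C_\e A_j^{n_1},\qquad n_1=1+2/a .$$
Therefore
$$M_j\le Ce^{-c_0j}|U_0|_\sigma+C\sum_{i\le j}e^{-c_0(j-i)}\big(\e M_i+C_\e A_i^{n_1}\big).$$
Multiply by $e^{c_0j/2}$ and take the maximum over the indices up to $j$. For small $\e$, the terms containing $M_i$ can be absorbed. This gives
$$M_j\le Ce^{-c_0j/2}|U_0|_\sigma+C\sum_{i\le j}e^{-c_0(j-i)/2}A_i^{n_1},$$
which implies \eqref{e4} and the last assertion. \endpf

\section{Proof of Theorem \ref{main}}

Let $d\ge0$ be a continuous function on $\cH^\sigma\times\cH^1$. For probability measures $\nu$ on $\cH^\sigma$ and $\nu'$ on $\cH^1$, let $\cT_d(\nu,\nu')$ be the least value of $\int d$ over all couplings of $\nu$ and $\nu'$. We shall use the convexity of this cost \cite[Theorem 4.8]{Vi}: for measurable families of probability measures and a probability measure $\pi$ on the index set,
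\begin{equation}\label{convex}
\cT_d\Big(\int\nu_\iota\,d\pi,\int\nu'_\iota\,d\pi\Big)\le\int\cT_d(\nu_\iota,\nu'_\iota)\,d\pi .
\end{equation}
Throughout, $U_0\in\cH^\sigma$ and $V_0\in\cH^1$, and $U$, $V$ denote solutions starting from these points. The proof consists of four steps.

\pf{Step 1. Choice of the parameters} Put $\eta=\eta_0/12$, $\cE_0=\cE(U_0)+\cE(V_0)$ and
$$\cW=\cW(U_0,V_0)=(1+|U_0|_\sigma)e^{\eta\cE_0},\qquad\cW_t=\cW(U(t),V(t)).$$
By \eqref{e1}, \eqref{e4} and H\"older's inequality, there are $C_*\ge1$ and $T_*$ such that, for any joint law of $U$ and $V$,
\begin{equation}\label{W}
\|\cW_t\|_{L^4(\Omega)}\le C_*(1+e^{-ct}|U_0|_\sigma)e^{\eta\cE_0/4},\qquad t\ge T_* .
\end{equation}
Suppose that $U$ and $V$ are driven by the same $Z$. By \eqref{weak} and Gronwall's inequality,
\begin{equation}\label{G}
|V(T)-U(T)|_0\le\cG\,|V_0-U_0|_0,\qquad\|\cJ\|\le\cG,
\end{equation}
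where
$$\cG=C_1\exp\Big(C_1\int_0^T\big(\cE(U)+\cE(V)\big)dt\Big)$$
and $C_1\ge1$ does not depend on $T$. By \eqref{e2}, there is $\alpha\in(0,1)$, independent of $T$, such that
$$\|\cG^\alpha\|_{L^4(\Omega)}\le C_*e^{cT/2}e^{\eta\cE_0/4},$$
after enlarging $C_*$. Now fix $T\ge\max\{T_0,T_*\}$ so large that
\begin{equation}\label{T}
C_*^2e^{-cT/2}\le\tfrac18,\qquad\kappa_T\le1,\qquad2C_*(2\kappa_T)^\alpha\le\tfrac18 .
\end{equation}
With $C_2=C_*^2e^{cT/2}$, we then have
\begin{equation}\label{GW}
\|\cG^\alpha\cW_T\|_{L^2(\Omega)}\le C_2\cW^{1/2}+\tfrac18\cW .
\end{equation}
Put $R=(8C_2)^2$ and choose $\e>0$ with $4(C_2+1)\e^{1/2}\le1/8$. For a constant $A\ge1$ to be fixed, define
$$d(U_0,V_0)=\min\big\{1,\ A\,\cW(U_0,V_0)\,|V_0-U_0|_0^\alpha\big\}.$$

\pf{Step 2. Contraction of nearby points} We claim that, if $A$ is large, then
\begin{equation}\label{contr}
\cT_d\big(P_T(U_0,\cdot),P_T(V_0,\cdot)\big)\le\tfrac12d(U_0,V_0)\quad\mbox{whenever }d(U_0,V_0)<1 .
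\end{equation}
Write $\varrho=|V_0-U_0|_0$. Then $d(U_0,V_0)=A\cW\varrho^\alpha$ and $\varrho<A^{-1/\alpha}$. Let $U=\cS(U_0,Z)$ and $V=\cS(V_0,Z)$. If $\cW\ge R$, then \eqref{G} and \eqref{GW} give
$$\E\,d(U(T),V(T))\le A\varrho^\alpha\,\E[\cG^\alpha\cW_T]\le\tfrac14A\varrho^\alpha\cW .$$

Suppose now that $\cW<R$. Take $\cL$ from Proposition \ref{control}, and set
$$g=\cL(Z)(V_0-U_0),\qquad V'=\cS(V_0,Z+\cI g).$$
The constants below do not depend on $A$. If $\|Z\|_{\cX_T}\ge\rho$, then $V'=V$. Let $\|Z\|_{\cX_T}<\rho$. By Lemma \ref{wp}, $U$ is bounded in $C([0,T];\cH^\sigma)$, and $V'$ is bounded in $C([0,T];\cH^1)$ with first component $v'$ bounded in $L^4(0,T;L^{12})$. Also $|V'(T)-V(T)|_1\le C\varrho$.

The difference $w=v'-u$ solves \eqref{lin} with $W_0=V_0-U_0$ and the additional source $-3uw^2-w^3$. By \eqref{weak} and Gronwall's inequality, $\sup_t\|w\|_2\le C\varrho$. By interpolation,
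$$\|3uw^2+w^3\|_{H^{-1}}\le C\|w\|_2^{3/2}\|w\|_6^{1/2}+C\|w\|_2^{7/5}\|w\|_{12}^{8/5}.$$
Consequently,
$$|V'(T)-U(T)|_0\le\big(\|\cJ+\cR\cL(Z)\|+C\varrho^{2/5}\big)\varrho .$$
Thus, for large $A$ and every $Z$,
$$|V'(T)-U(T)|_0\le2\cG\varrho,\qquad\cW(U(T),V'(T))\le2\cW_T .$$
On the event in Proposition \ref{control}(3), the first bound improves to $2\kappa_T\varrho$. From \eqref{W}, \eqref{T}, \eqref{GW} and the Cauchy--Schwarz inequality, we get
$$\E\,d(U(T),V'(T))\le A\varrho^\alpha\Big(2(2\kappa_T)^\alpha\E\cW_T+4\e^{1/2}\|\cG^\alpha\cW_T\|_{L^2(\Omega)}\Big)\le\tfrac14A\varrho^\alpha\cW .$$
By Lemma \ref{tv}, the law of $V'(T)$ is within $C\varrho$ of $P_T(V_0,\cdot)$ in total variation. Glue the coupling $(U(T),V'(T))$ to a maximal coupling of these two laws. Since $d\le1$, the additional cost is at most $C\varrho$, which is below $\frac14A\varrho^\alpha$ for large $A$. This proves \eqref{contr}. We now fix $A$.

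As $d\le1$, the left side of \eqref{contr} is at most $d(U_0,V_0)$ for all pairs. By \eqref{convex}, \eqref{contr} remains true with $T$ replaced by any positive multiple of $T$.

\pf{Step 3. Global contraction} By \eqref{W} and \eqref{T}, there is $C_3$ such that, for every coupling,
\begin{equation}\label{lyap}
\E\cW_t\le\tfrac14\cW+C_3,\qquad\forall\,t\ge T .
\end{equation}
Consider the pairs with $\cW\le4C_3$. For $Z=0$, Proposition \ref{energy} shows that $\cW_t$ stays bounded and $|V(t)-U(t)|_0\to0$, uniformly over these pairs. So there is a multiple $T_1$ of $T$ for which $d(U(T_1),V(T_1))\le1/4$. By Lemma \ref{wp}, $d(U(T_1),V(T_1))\le1/2$ when $Z$ lies in a small ball of $\cX_{T_1}$ centered at $0$. This ball has probability $p_0>0$, because $Z$ is a centered Gaussian element of a separable Banach space. Hence
\begin{equation}\label{small}
\cT_d\big(P_{T_1}(U_0,\cdot),P_{T_1}(V_0,\cdot)\big)\le1-p_0/2\quad\mbox{if }\cW\le4C_3 .
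\end{equation}

For $\beta>0$, put $D=\big(d\,(1+\beta\cW)\big)^{1/2}$. Take a coupling at time $T_1$ that is optimal for $d$. By the Cauchy--Schwarz inequality and \eqref{lyap},
$$\big(\E D(U(T_1),V(T_1))\big)^2\le\E\,d(U(T_1),V(T_1))\,\big(1+\beta\cW/4+\beta C_3\big).$$
By \eqref{contr} and \eqref{small}, the right side is at most $D(U_0,V_0)^2$ times
$$\begin{cases}
\frac12(1+\beta C_3)&\mbox{if }d(U_0,V_0)<1,\\[1mm]
(1+2\beta C_3)/(1+4\beta C_3)&\mbox{if }d(U_0,V_0)=1\mbox{ and }\cW>4C_3,\\[1mm]
(1-p_0/2)(1+\beta C_3)&\mbox{if }d(U_0,V_0)=1\mbox{ and }\cW\le4C_3 .
\end{cases}$$
For small $\beta$, all three numbers are less than $1$. By \eqref{convex}, there is $\varkappa<1$ such that
\begin{equation}\label{gap}
\cT_D(\nu P_{T_1},\nu'P_{T_1})\le\varkappa\,\cT_D(\nu,\nu')
\end{equation}
for all probability measures $\nu$ on $\cH^\sigma$ and $\nu'$ on $\cH^1$.

\pf{Step 4. Conclusion} By \eqref{e1} and \eqref{e4}, the solution starting from $0$ satisfies
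$$\sup_{t\ge0}\E\big[(1+|U(t)|_\sigma)e^{\eta\cE(U(t))}\big]<\infty .$$
The embedding $\cH^\sigma\subset\cH^1$ is compact. The Krylov--Bogolyubov theorem and lower semicontinuity therefore give an invariant measure $\mu$ with $\int(1+|U|_\sigma)e^{\eta\cE(U)}d\mu<\infty$.

Let $V_0\in\cH^1$ and $t=jT_1+t'$ with $0\le t'<T_1$. Apply \eqref{gap} $j$ times to $\mu$ and $P_{t'}(V_0,\cdot)$, and bound the initial cost by the product coupling and \eqref{e1}. For some $c_1>0$, this gives
$$\cT_D\big(\mu,P_t(V_0,\cdot)\big)\le Ce^{-c_1t}e^{\eta\cE(V_0)}.$$
Note that $D(U,V)\ge\min\{1,|U-V|_0\}$.

Let $f$ be as in the theorem, and let $\Pi^M$ be the Fourier projection onto $|k|\le M$, where $M\ge1$. Then $|f(\Pi^MU)-f(\Pi^MV)|\le CM\,D(U,V)$. The error made by replacing $f$ with $f\circ\Pi^M$ is controlled by \eqref{e3} and the moment bound on $\mu$. Thus
$$\Big|\E f(V(t))-\int f\,d\mu\Big|\le C\big(Me^{-c_1t}+M^{-1/2}+e^{-c_0t}\big)e^{\eta\cE(V_0)}.$$
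With $M=e^{c_1t/2}$, the right side is at most $Ce^{-c_2t}e^{\eta\cE(V_0)}$ for some $c_2>0$.

It remains to improve the prefactor. If $e^{-ct/2}\cE(V_0)\le1$, use the Markov property at time $t/2$ and \eqref{e1}. This gives the bound $Ce^{-c_2t/2}$. Otherwise, the left side is at most
$$2\le2\big(e^{-ct/2}\cE(V_0)\big)^{1/4}\le C(1+|V_0|_1)e^{-ct/8}.$$
This proves \eqref{mix}. Finally, if $\mu'$ is any invariant probability measure on $\cH^1$, dominated convergence gives
$$\int f\,d\mu'=\lim_{t\to\infty}\int P_tf\,d\mu'=\int f\,d\mu .$$
Hence $\mu'=\mu$. \endpf

\section{Appendix A: Proof of Lemma \ref{wp}}

For $r\in\{1,\sigma\}$, the map $u\mapsto u^3$ is Lipschitz on bounded sets from $H^r$ to $H^{r-1}$. This gives local existence and uniqueness. By Gronwall's inequality, it also gives the Lipschitz property once an a priori bound is known.

Let $Z^1$ be the first component of $Z$, so that $\|Z^1\|_\infty\le C\|Z\|_{\cX_T}$. Then $U-Z=(v,v_t)$, where
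$$v_{tt}+2\gamma v_t-\Delta v+mv+(v+Z^1)^3=0 .$$
Hence
$$\frac d{dt}\cE(v,v_t)\le\|v_t+\gamma v\|_2\,\|(v+Z^1)^3-v^3\|_2\le C\big(1+\cE(v,v_t)\big),$$
with $C$ depending on $\|Z\|_{\cX_T}$. This bounds $U$ in $\cH^1$. Next, \eqref{str} bounds $u$ in $L^4(0,T;L^{12})$. Finally, \eqref{prod} gives $\|u^3\|_{H^{\sigma-1}}\le C\|u\|_{12}^2|U|_\sigma$. If $U_0\in\cH^\sigma$, Gronwall's inequality then bounds $U$ in $\cH^\sigma$. \endpf

\section{Appendix B: Proof of Lemma \ref{tv}}

Let $\epsilon_1,\dots,\epsilon_n$ be the chosen basis of $\cU_n$, and put $\xi_j=\int_0^T\langle\epsilon_j,dB\rangle$. The vector $\xi=(\xi_j)$ has the standard normal law $\Gamma$ on $\mathbb R^n$, and $\E[\xi_jZ]=\cI\epsilon_j$. Therefore
$$Z=\sum_j\xi_j\,\cI\epsilon_j+Z^\perp,$$
with $Z^\perp$ independent of $\xi$.

Put $\varrho=\sup\|g\|+\operatorname{Lip}g$. For fixed $Z^\perp$, the shift by $\cI g(Z)$ amounts to a map $H(\xi)=\xi+h(\xi)$ of $\mathbb R^n$, with $\sup|h|+\operatorname{Lip}h\le C\varrho$. We may assume that $C\varrho\le1/2$, since otherwise the assertion is trivial. Then $H$ is a bi-Lipschitz bijection. By the change of variables formula, every Borel set $E$ satisfies
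$$|\Gamma(H^{-1}E)-\Gamma(E)|\le\int\Big|1-\det(I+Dh)\,e^{-\xi\cdot h-|h|^2/2}\Big|\,d\Gamma\le C\varrho .$$
Integrating over $Z^\perp$ completes the proof. \endpf

\end{document}
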